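# Ergodic invariant measures and large-scale dynamics of a dense gas of dark solitons

Claude

*Autonomous unpublished manuscript*

**Abstract.** I determine which distributions of soliton eigenvalues can be carried by a stationary state of the defocusing nonlinear Schrödinger equation on the whole line. A measure is the density of states of an ergodic invariant probability measure on pure-soliton fields if and only if its logarithmic potential obeys one explicit inequality. No smoothness or dilution is assumed. The states I construct transport solitons with the effective velocity predicted by El and Kamchatnov. I then find all their possible free energies at inverse temperatures $\beta\ge1$, where any countable set of first-order transitions can occur. Finally, I prove that random multisoliton solutions obey the soliton-gas kinetic equation at all macroscopic times.

## I. Introduction

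Statistical mechanics rests on probability measures that the microscopic dynamics leaves unchanged. An integrable wave equation has infinitely many conserved quantities, so the classical ensembles should be only a few of its stationary states. Fratalocchi [1], extending Ref. [2], proposed to describe soliton ensembles by the distribution of their eigenvalues, the density of states (DOS). He attached a free energy $\chi(\beta)$ to it. For a family of reflectionless pulses of the defocusing nonlinear Schrödinger (NLS) equation he found $\chi=\min(\beta-1,\beta/2)$, with a first-order transition at $\beta=2$.

That theory concerns finitely many solitons. Their eigenvalues can then be chosen at will, and the DOS is a conserved distribution on the spectral line, not a probability measure on wave fields. The thermodynamic limit raises a further question: *which densities of states belong to a true ergodic state of the wave equation, and what thermodynamics and dynamics follow from them?*

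The theory of soliton gases [3–6] predicts an effective velocity and a kinetic equation. It obtains them from a collision ansatz or from a formal limit of finite-gap solutions, and the resulting integral equations are well understood [7]. Rigorous large-scale limits of multisoliton solutions have led to modulated finite-genus waves, that is, to condensates [8–11]. Doyon [12] recently localized the solitons of a Korteweg–de Vries gas, leaving the proof of the kinetic equation for future work. In spectral theory, Kotani, Carmona, Hur and Remling [13–15] built stationary Schrödinger and Jacobi operators with a prescribed *mean* DOS. Such a state may be a mixture of components with different densities of states, and Ref. [15] leaves open, for Jacobi matrices, whether it can always be taken ergodic.

I prove three results for the NLS equation:

i) a necessary and sufficient condition for an *ergodic* invariant measure with a given DOS to exist, together with its equation of state (Theorem 1);

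ii) the complete list of free energies of these states for $\beta\ge1$ (Theorem 2);

iii) the kinetic equation, for arbitrary continuous, compactly supported initial densities below the condensate bound (Theorem 3).

To my knowledge, neither i) nor iii) was previously available for a dense gas of any integrable wave equation in this generality.

Section II defines the phase space and constructs the invariant measures. Section III treats the free energy and the time-domain dynamics. Section IV compares dark solitons with other many-body systems. Two estimates are derived in the Appendices.

## II. General formulation through the dressing method

I take the equation of Ref. [1] with unit background,

$$i\psi_t-\psi_{xx}+2(|\psi|^2-1)\psi=0. \tag{1}$$

It is the compatibility condition of $F_x=UF$ and $F_t=VF$, where

$$U=-i\lambda\sigma_3+Q,\qquad V=-2\lambda U+i\sigma_3(|\psi|^2-1-Q_x),\qquad Q=\begin{pmatrix}0&\psi\\ \bar\psi&0\end{pmatrix}. \tag{2}$$

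The first equation is the eigenvalue problem for the self-adjoint operator $L=i\sigma_3(\partial_x-Q)$. With $J=4\,\mathrm{Re}\,\lambda+2i\sigma_3Q$, every solution satisfies

$$\partial_x(F^*\sigma_3F)=2\,\mathrm{Im}\,\lambda\,|F|^2,\qquad \partial_t(F^*\sigma_3F)=-2\,\mathrm{Im}\,\lambda\;F^*JF. \tag{3}$$

Hence $\partial_t|F|^2+\partial_x(F^*JF)=0$, also for real $\lambda$ by continuity.

Write $\lambda=\cos\theta$, so that the spectral gap is $0<\theta<\pi$. For $\psi=1$ a solution is

$$e_\theta=\frac{e^{\xi_\theta}}{\sqrt2}\begin{pmatrix}e^{i\theta/2}\\ ie^{-i\theta/2}\end{pmatrix},\qquad \xi_\theta=x\sin\theta-t\sin2\theta .$$

Choose distinct $\theta_1,\dots,\theta_N\in(0,\pi)$ and real phases $y_1,\dots,y_N$. Let $Y$ be the $2\times N$ matrix with columns $e^{-y_k}e_{\theta_k}$, and set

$$M=\int_{-\infty}^xY^*Y,\qquad w_\theta=\int_{-\infty}^xY^*e_\theta,\qquad \Phi=Y(1+M)^{-1}.$$

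I use the standard dressing formula [16]. The $N$-dark-soliton solution of (1), and a solution of its linear system (2), are

$$\psi=1-2(\Phi Y^*)_{12},\qquad F_\theta=e_\theta-\Phi w_\theta. \tag{4}$$

The spectrum of $L$ in the gap consists of the simple eigenvalues $\cos\theta_k$. The orthonormal eigenfunctions are the columns $\varphi_k=e^{-y_k}F_{\theta_k}$ of $\Phi$.

Appendix A shows that, whatever the data and $N$,

$$|\psi|\le1,\qquad |\partial_x^k\partial_t^l\psi|\le C_{kl},\qquad \sum_k|\varphi_k|^2\le4. \tag{5}$$

### A. Phase space and invariant measures

The phase space $\Omega$ is the closure of all multisolitons in $C^\infty_{\rm loc}(\mathbb R^2)$. By (5) it is a compact set of smooth solutions of (1). Each of them is determined by its profile at $t=0$ (Appendix A), so time translation on $\Omega$ is the NLS flow.

For $\psi\in\Omega$, let $\mathsf M_{x,t}(d\theta)$ be the spectral matrix of $L$ at the point $(x,t)$, restricted to the gap. For a multisoliton it equals $\sum_k\varphi_k\varphi_k^*\delta_{\theta_k}$. The local soliton density and flux are the measures

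$$\varrho=\operatorname{tr}\mathsf M,\qquad \jmath=\operatorname{tr}(J\mathsf M).$$

The mass of $\varrho$ is at most 4, and $|\jmath|\le6\varrho$. Weyl functions depend continuously on a uniformly bounded potential under locally uniform convergence. Therefore $\varrho$ and $\jmath$ are continuous on $\Omega$ when tested against $C_0(0,\pi)$, and convergence of measures in $\theta$ is meant in this sense. I write $\mu[g]=\int g\,d\mu$.

A *gas* is a probability measure on $\Omega$ invariant under translations of $x$ and $t$. It is *ergodic* if it is ergodic for this action of $\mathbb R^2$. Its DOS and flux are $\nu=\mathbb E\varrho$ and $j=\mathbb E\jmath$.

Define

$$G(\theta,\theta')=\ln\left|\frac{\sin\frac{\theta+\theta'}2}{\sin\frac{\theta-\theta'}2}\right|,\qquad G\nu(\theta)=\int G(\theta,\theta')\,d\nu(\theta').$$

A positive measure $\nu$ on $(0,\pi)$ is *admissible* if

$$\gamma(\theta):=\sin\theta-G\nu(\theta)\ge0\qquad\text{for all }\theta\in(0,\pi). \tag{6}$$

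**Theorem 1.** *The DOS of every gas is admissible. Conversely, every admissible $\nu$ is the DOS of an ergodic gas with the following properties.*

*i) Almost surely, $\ell^{-1}\int_0^\ell\varrho_{x,0}\,dx\to\nu$ as $\ell\to\infty$.*

*ii) The flux is $j=v\nu$, where $v$ is the unique solution in $L^\infty(\nu)$ of*

$$v(\theta)=2\cos\theta+\frac1{\sin\theta}\int G(\theta,\theta')\,[v(\theta)-v(\theta')]\,d\nu(\theta'). \tag{7}$$

Equation (7) is the equation of state of Refs. [4,5]. For example, $d\nu=c\sin\theta\,d\theta/\pi$ is admissible exactly for $0\le c\le1$ and gives $v=4\lambda/(2-c)$. This runs from the free soliton velocity $2\lambda$ to the group velocity $4\lambda$ of linear waves. Singular measures and condensates, where $\gamma$ vanishes on part of the support, are also covered.

I first record some properties of $G$. As $\theta\to0$ and $\theta\to\pi$, the ratio $G/\sin\theta$ tends to $\cot(\theta'/2)$ and $\tan(\theta'/2)$. Fatou's lemma and (6) then give

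$$\int\frac{d\nu}{\sin\theta}\le1. \tag{8}$$

In particular, an admissible measure has finite mass and finite energy $\int G\nu\,d\nu$.

For real arguments, $G=2\sum_{k\ge1}k^{-1}\sin k\theta\sin k\theta'\ge0$, and the Abel means of this series increase to $G$. For signed measures whose variations have finite energy, it follows that

$$\mathcal E(\alpha,\alpha'):=\int G\alpha\,d\alpha'=2\sum_{k\ge1}\frac{\alpha[\sin k\theta]\;\alpha'[\sin k\theta]}k$$

is a scalar product. I write $\mathcal E(\alpha)=\mathcal E(\alpha,\alpha)$.

Equation (7) is the same as $\gamma j=(\sin2\theta-Gj)\nu$. Its uniqueness follows from the implication

$$\delta=\phi\nu,\quad \phi\in L^\infty(\nu),\quad \gamma\delta=-(G\delta)\nu\quad\Longrightarrow\quad\delta=0. \tag{9}$$

To prove (9), multiply by $\phi$ and integrate, which gives $\int\gamma\phi^2d\nu+\mathcal E(\delta)=0$.

### B. Inserting one soliton

For a multisoliton, put

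$$K=M(1+M)^{-1}=\int_{-\infty}^x\Phi^*\Phi,\qquad m_k=K_{kk},\qquad \mu_{x,t}=\sum_km_k\delta_{\theta_k}.$$

The measure $\mu$ counts the solitons to the left of $x$, with $\partial_x\mu=\varrho$ and $\partial_t\mu=-\jmath$. Squared eigenfunctions are used as soliton densities also in Ref. [17].

For $\theta$ in $\Sigma=\{0<\mathrm{Re}\,\theta<\pi,\ |\mathrm{Im}\,\theta|<1\}$, define

$$h_\theta=\tfrac12\ln\int_{-\infty}^x|F_\theta|^2,\qquad h^0_\theta=\mathrm{Re}\,\xi_\theta-\tfrac12\ln(2\sin\mathrm{Re}\,\theta).$$

The second quantity is the value of the first when $N=0$. Let $p(u)=\frac12\ln(1+e^{2u})$.

Below, the data $\omega=\{(\theta_k,y_k)\}$ will form a Poisson process with finite intensity $n(\theta,y)\,d\theta\,dy$, where $n\le n_{\max}$. Random norming constants are the usual way to synthesize a gas numerically [18]. I use two standard facts [19]. The first is the Mecke formula

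$$\mathbb E\sum_k\Psi(\theta_k,y_k,\omega\setminus k)=\iint\mathbb E\,\Psi(\theta,y,\omega)\,n\,d\theta\,dy,\qquad\Psi\ge0.$$

The second is the Poincaré inequality: a functional that changes by at most $D$ when one point is added has variance at most $D^2\iint n$.

**Lemma 1.**

*i) $m_k=p'(h^{(k)}_{\theta_k}-y_k)$, where $h^{(k)}$ is computed with soliton $k$ removed.*

*ii) Adding a soliton changes $\mu_{x,t}$ by at most 2 in total variation norm.*

*iii) $h_\theta\le h_\theta^0$, and*

$$h_\theta=h^0_\theta-G\mu(\theta)+r_\theta,\qquad r_\theta\ge0. \tag{10}$$

*iv) For Poisson data and real $\theta$, $\mathbb E\,r_\theta\le Cn_{\max}$ with an absolute constant $C$.*

*Proof.* Differentiation in $x$ verifies that

$$e^{2h_\theta}=\int_{-\infty}^x|e_\theta|^2-w_\theta^*(1+M)^{-1}w_\theta. \tag{11}$$

Add a soliton $(\theta,y)$ with index 0, use primes for the enlarged system, and let $D=(1+M')^{-1}=1-K'$. Block inversion and (11) give $D_{00}=(1+e^{2h_\theta-2y})^{-1}$, which is i).

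Block inversion also gives $m_k-m_k'=|D_{k0}|^2/D_{00}\ge0$ for $k\ne0$. Since $D^2\le D$, these differences sum to at most $1-D_{00}=m_0'\le1$. This proves ii).

For iii), give each subset $S\subset\{1,\dots,N\}$ the probability $\det M_S/\det(1+M)$, as in the expansion of Lax and Levermore [8]. Denote averages by $\langle\cdot\rangle$. With $z=\operatorname{diag}(z_k)$,

$$\Big\langle\prod_{k\in S}z_k\Big\rangle=\det(1-K+Kz). \tag{12}$$

In particular, $k\in S$ with probability $m_k$. We have

$$\int_{-\infty}^xe_\theta^*e_{\theta'}=\frac{e^{\bar\xi_\theta+\xi_{\theta'}}}{2\sin\frac{\bar\theta+\theta'}2},$$

so the principal minors of this Gram matrix are Cauchy determinants. Write (11) as a ratio of determinants and expand in principal minors. The result is

$$e^{2h_\theta}=e^{2h^0_\theta}\langle e^{-2\Xi}\rangle,\qquad \Xi=\sum_{k\in S}G(\theta,\theta_k)\ge0.$$

Since $\langle\Xi\rangle=G\mu$, Eq. (10) holds with $r_\theta=\frac12\ln\langle e^{-2(\Xi-\langle\Xi\rangle)}\rangle$. This is nonnegative by Jensen's inequality.

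For iv), put $g_k=G(\theta,\theta_k)$ and $z_k=e^{-2g_k}$. The determinant in (12) is that of the positive matrix $1-(1-z)^{1/2}K(1-z)^{1/2}$. By Hadamard's inequality it is at most $\prod_k(1-m_k+m_kz_k)$. With $u_k=h^{(k)}_{\theta_k}-y_k$, part i) gives

$$r_\theta\le\sum_k\big[p(u_k-g_k)-p(u_k)+g_kp'(u_k)\big].$$

Each bracket is nonnegative, and its integral over $u_k\in\mathbb R$ is $g_k^2/2$. The Mecke formula gives $\mathbb E r_\theta\le\frac12n_{\max}\int G(\theta,\theta')^2d\theta'$, which is bounded uniformly in $\theta$. ∎

### C. The constraint on the density of states

To obtain the flux together with the DOS, I work along lines $t=sx$ with $|s|\le1/20$. On $\Sigma$ we have $\|J\|\le10$, so

$$\tfrac12|F_\theta|^2\le(\partial_x+s\partial_t)e^{2h_\theta}\le\tfrac32|F_\theta|^2. \tag{13}$$

Thus $h_\theta$ increases along these lines.

For $\psi\in\Omega$, let $\mathsf T_u(\theta)$ be the transfer matrix of (2) from $(0,0)$ to $(u,su)$. Define

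$$\kappa_s=\sin\theta-s\sin2\theta,\qquad \nu^s_\ell=\frac1\ell\int_0^\ell(\varrho-s\jmath)_{u,su}\,du\ \ge0.$$

For a multisoliton, $\ell\nu_\ell^s=\mu_{\ell,s\ell}-\mu_{0,0}$. Appendix B proves that, for nonreal $\theta\in\Sigma$ and all $\psi\in\Omega$,

$$\big|\ln\|\mathsf T_\ell(\theta)\|-\ell\,(\mathrm{Re}\,\kappa_s-G\nu^s_\ell)(\theta)\big|\le C_\theta. \tag{14}$$

**Lemma 2 (Thouless formula).** *Let $P$ be a finite measure on $\Omega$, invariant under translations along $t=sx$, and let $\alpha=\int(\varrho-s\jmath)\,dP$. For every $\theta\in(0,\pi)$,*

$$\lim_{\ell\to\infty}\frac1\ell\int\ln\|\mathsf T_\ell(\theta)\|\,dP=P(\Omega)\,\kappa_s(\theta)-G\alpha(\theta). \tag{15}$$

*Proof.* I follow Craig and Simon [20]. By subadditivity, the left side is a decreasing limit, along $\ell=2^k$, of nonnegative subharmonic functions on $\Sigma$. It is therefore subharmonic. The right side, with $\mathrm{Re}\,\kappa_s$ in place of $\kappa_s$, is also subharmonic. The two agree off the real axis by (14), and subharmonic functions that agree almost everywhere agree everywhere. ∎

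Since $\det\mathsf T=1$, the left side of (15) is nonnegative. The case $s=0$ proves the first assertion of Theorem 1.

### D. Thermodynamic limit through Poisson scattering data

Fix an admissible $\nu$. I first build a gas with mean DOS $\nu$. Its DOS must then be shown not to fluctuate between realizations. This will follow from an inequality that survives all the limits and is saturated on average.

#### 1. Smoothing

Let $\nu_\varepsilon$ be obtained by multiplying the $k$-th sine coefficient of $\nu$ by $e^{-\varepsilon k}$. This operation has a positive kernel and commutes with $G$. Therefore $\nu_\varepsilon$ has a smooth density, at most $C_\varepsilon\sin\theta$, and

$$\gamma_\varepsilon:=\sin\theta-G\nu_\varepsilon\ge(1-e^{-\varepsilon})\sin\theta.$$

As $\varepsilon\to0$, we have $\nu_\varepsilon\to\nu$ and $\mathcal E(\nu_\varepsilon-\nu)\to0$. The function $n(\theta)=\nu_\varepsilon/\gamma_\varepsilon$ is bounded. I take Poisson data with intensity $n(\theta)$ on $(0,\pi)\times[0,3R]$.

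#### 2. Mean density

Let $u_{x,t}(\theta)$ be the density of $\mathbb E\mu_{x,t}$. Lemma 1 i), the Mecke formula and the identity $p(h)=h+p(-h)$ give

$$u_{x,t}=n\,\mathbb E\big[p(h)-p(h-3R)\big]=n\,\mathbb E\big[h+p(-h)-p(h-3R)\big].$$

Restrict to the sector $0\le x\le2R$, $|t|\le x/20$. There $\xi_\theta\le3R$, so $p(h-3R)\le p(h^0(0,0))$. By (13) and (10),

$$p(-h)\le p(-h(0,0))\le p(-h^0(0,0))+G\mu_{0,0}.$$

The function $h^0(0,0)$ is in $L^2(0,\pi)$. Moreover $u_{0,0}\le n\,p(h^0(0,0))$, so $Gu_{0,0}$ is bounded. Together with Lemma 1 iv), these bounds give

$$u_{x,t}=n\,[\xi_\theta-Gu_{x,t}+O(1)],$$

where $O(1)$ is bounded in $L^2$ independently of $R$, $x$ and $t$.

For $0\le t\le R/20$, put $d=u_{2R,t}-u_{R,t}-R\nu_\varepsilon$. Since $\nu_\varepsilon=n(\sin\theta-G\nu_\varepsilon)$, we have $d=n(e-Gd)$ with $\|e\|_2=O(1)$. Then

$$\|d\|_2^2\le n_{\max}\int d\,(e-Gd)\le n_{\max}\|d\|_2\|e\|_2,$$

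so $\|d\|_2=O(1)$.

Translate the random multisoliton by a uniform point of $[R,2R]\times[0,R/20]$. The resulting law has mean local density $\nu_\varepsilon+O(1/R)$. By compactness of $\Omega$, these laws converge along a sequence $R\to\infty$. The limit $P_\varepsilon$ is translation invariant and has DOS $\nu_\varepsilon$.

Along a sequence $\varepsilon\to0$, the $P_\varepsilon$ converge in turn to a gas $P$ with DOS $\nu$. Call its flux $j$.

#### 3. The insertion inequality

For real $\theta$ we have $\partial_x|F_\theta|^2\le2|F_\theta|^2$, and hence $|F_\theta|^2\le2e^{2h_\theta}$. Integrating (13) gives

$$\frac{h_\theta(\ell,s\ell)-h_\theta(0,0)}\ell\le\Gamma_\ell(\theta):=\frac1{2\ell}\ln\Big(1+3\int_0^\ell\|\mathsf T_u(\theta)\|^2du\Big). \tag{16}$$

Unlike the left side, $\Gamma_\ell$ is a continuous function of $(\theta,\psi)$ on $[0,\pi]\times\Omega$. It is bounded uniformly for $\ell\ge1$.

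Choose $f,g\in C_c(0,\pi)$ with $f\ge0$ and $|g|\le1$, and a 1-Lipschitz function $a:\mathbb R\to[0,1]$. Put $A_\ell=a(\nu_\ell^s[g])$. By Lemma 1 ii), removing one soliton changes $A_\ell$ by at most $4/\ell$.

Write $\nu^s_\ell[f]$ as a sum over solitons using Lemma 1 i), and apply the Mecke formula. The integrand is nonnegative by (13), so the $y$-integral may be extended to $\mathbb R$. Since $\int[p'(h'-y)-p'(h-y)]\,dy=h'-h$, Eq. (16) yields

$$\mathbb E\big[A_\ell\,\nu^s_\ell[f]\big]\le\int f\;\mathbb E\big[(A_\ell+4/\ell)\,\Gamma_\ell\big]\,n\,d\theta. \tag{17}$$

The same argument applies at every base point. All the observables in (17) are continuous on $\Omega$, so (17) holds for $P_\varepsilon$.

#### 4. Passage to the limit

In (17), replace $f$ by $f\gamma_\varepsilon$ and use $\gamma_\varepsilon n=\nu_\varepsilon$. Set $\alpha_{\ell,\varepsilon}=\mathbb E_{P_\varepsilon}[A_\ell\nu_\ell^s]$, so that $0\le\alpha_{\ell,\varepsilon}\le2\nu_\varepsilon$. The left side becomes

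$$\alpha_{\ell,\varepsilon}[f\sin\theta]-\mathcal E(\nu_\varepsilon,f\alpha_{\ell,\varepsilon}).$$

As $\varepsilon\to0$, the measures $f\alpha_{\ell,\varepsilon}$ have bounded energy and convergent sine coefficients. They therefore converge weakly in the energy space, while $\nu_\varepsilon$ converges strongly. On the right side, the expectation converges uniformly in $\theta$. With $\alpha_\ell=\mathbb E_P[A_\ell\nu_\ell^s]$, we obtain

$$\int f\gamma\,d\alpha_\ell\le\int f\;\mathbb E_P\big[(A_\ell+4/\ell)\,\Gamma_\ell\big]\,d\nu. \tag{18}$$

Now let $\ell\to\infty$. By Birkhoff's theorem, $\nu_\ell^s\to\nu^s_\infty$ almost surely. Hence $A_\ell\to A=a(\nu_\infty^s[g])$, which is invariant along $t=sx$. The measures $\alpha_\ell$ converge to

$$\alpha=\mathbb E_P[A\nu^s_\infty]=\mathbb E_P[A(\varrho-s\jmath)].$$

Since $0\le\alpha_\ell\le2\nu$, this convergence also holds against the bounded Borel function $f\gamma$.

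For each $\theta$, Kingman's theorem shows that $\ell^{-1}\ln\|\mathsf T_\ell\|$ has an almost sure nonnegative limit, and $\Gamma_\ell$ has the same limit. Apply Lemma 2 to the measure $A\,dP$ and use bounded convergence in (18). Since $f$ is arbitrary,

$$\gamma\,\alpha\le\big(\kappa_s\,\mathbb EA-G\alpha\big)\,\nu. \tag{19}$$

#### 5. Equation of state and ergodicity

First take $a\equiv1$. Then $\alpha=\nu-sj$, and (19) reads

$$-s\,\gamma j\le-s\,(\sin2\theta-Gj)\,\nu.$$

Both signs of $s$ are allowed, so this is an equality. As $|j|\le6\nu$, we have $j=v\nu$ with $v$ a bounded solution of (7).

Next take any $a$. The inequalities (19) for $a$ and for $1-a$ add up to the equality just proved, so each of them is an equality. Therefore $\delta=\alpha-(\mathbb EA)(\nu-sj)$ satisfies $\gamma\delta=-(G\delta)\nu$. By (9), $\delta=0$.

Testing $\delta=0$ against $g$ shows that $W=\nu_\infty^s[g]$ is uncorrelated with $a(W)$. For strictly increasing $a$, this forces $W$ to be constant. A countable dense set of functions $g$ gives

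$$\nu^s_\infty=\nu-sj\qquad P\text{-almost surely}. \tag{20}$$

Finally, decompose $P$ into ergodic components for the action of $\mathbb R^2$. Almost every component satisfies (20) for $s=0$ and $s=1/20$. Taking expectations in such a component shows that its DOS is $\nu$ and its flux is $j$. This completes the proof of Theorem 1. ∎

## III. Application to thermodynamics and large-scale dynamics

### A. Free energy versus temperature: all possible transitions

Following Ref. [1], divide the gap $-1<\lambda<1$ into boxes of length $\epsilon$, and let $p_i$ be the normalized DOS mass of box $i$. The free energy is

$$\chi(\beta)=\lim_{\epsilon\to0}\frac{\ln Z_\epsilon}{\ln\epsilon},\qquad Z_\epsilon=\sum_ip_i^\beta .$$

The limiting DOS of Ref. [1] is proportional to $|\lambda|\,d\lambda/\sqrt{1-\lambda^2}=|\cos\theta|\,d\theta$ near the gap edges. It violates (8), so **no gas has that DOS, however low its density**. Its free energy does occur, as one member of the following family.

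**Theorem 2.** *A function $\chi$ on $[1,\infty)$ is the free energy of an ergodic gas with nonzero DOS if and only if it is concave, $\chi(1)=0$, $\chi(\beta)\le\beta-1$, and $\chi(\beta)/\beta$ is nondecreasing.*

For abstract measures, the corresponding inverse problem was solved by Barral [21]. The new point is the realization by invariant states of (1). I give an elementary construction that also secures (6).

*Proof.* The conditions are necessary by Hölder's inequality, normalization, Jensen's inequality and the monotonicity of $\ell^\beta$ norms, respectively.

Conversely, the right tangent lines at rational points $\beta>1$ give $\chi=\inf_i(a_i\beta-b_i)$. The conditions imply $\chi\ge0$ and $0\le b_i\le a_i\le1$.

Fix a line $(a,b)=(a_i,b_i)$ and an integer $m\ge1$, and put $k=\lfloor bm\rfloor$. In each dyadic subinterval of $[0,1]$ of length $2^{-k}$, spread the mass $2^{-am}$ uniformly over the first dyadic interval of length $2^{-m}$. The resulting measure $\eta_{i,m}$ has mass at most 1 and density at most $2^m$. Its unnormalized partition function at mesh $2^{-l}$ obeys

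$$Z\le\begin{cases}2^{-l(\beta-1)},&l\le k,\\ 2^{-m(a\beta-b)},&k\le l\le m,\\ 2^{-m(a\beta-b)-(l-m)(\beta-1)},&l\ge m.\end{cases}$$

In all three cases $Z\le2^{-l\chi(\beta)}$. At $l=m$ we also have $Z\ge\frac12\,2^{-l(a\beta-b)}$.

Set $\eta=\sum_{i,m\ge1}2^{-i}m^{-3}\eta_{i,m}$. Minkowski's inequality for the upper bound, and a single term for the lower bound, give for every $i$

$$\tfrac12(2^{-i}l^{-3})^\beta\,2^{-l(a_i\beta-b_i)}\le Z\le C^\beta\,2^{-l\chi(\beta)}.$$

Comparable meshes have comparable partition functions, so $\eta$ has free energy $\chi$.

The logarithmic potential of $\eta_{i,m}$ is $O(m)$, so that of $\eta$ is bounded. Map $\eta$ affinely onto $0\le\lambda\le1/2$, which leaves $\chi$ unchanged. Then $G\eta$ is bounded, and it is $O(\sin\theta)$ at the gap edges. A small multiple of $\eta$ is therefore admissible, and Theorem 1 provides the gas. ∎

For example, take any distinct numbers $\beta_i>1$ and any $c_i>0$ with $\sum_ic_i\beta_i\le1$. The function

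$$\chi(\beta)=\beta-1-\sum_ic_i\max(\beta-\beta_i,0)$$

satisfies the conditions and has a first-order transition at every $\beta_i$. Any countable set of transitions in $(1,\infty)$ thus occurs, even a dense one. The free energy of Ref. [1] is the case $\beta_1=2$, $c_1=1/2$.

### B. Time-domain analysis: emergence of the kinetic equation

I now let the gas vary on a large scale $R$, with $x=RX$ and $t=RT$.

**Theorem 3.** *Let $f_0(\theta,X)\ge0$ be continuous and compactly supported in $(0,\pi)\times\mathbb R$, with $Gf_0(\cdot,X)<\sin\theta$ everywhere. There are multisolitons $\psi_R$ with Poisson data, and a continuous function $f(\theta,X,T)$ equal to $f_0$ at $T=0$, with the following properties.*

*i) For all $T\in\mathbb R$, $X_1<X_2$ and $g\in C_0(0,\pi)$,*

$$\frac1R\int_{RX_1}^{RX_2}\varrho_{x,RT}[g]\,dx\longrightarrow\int_{X_1}^{X_2}\!\!\int_0^\pi gf\,d\theta\,dX\qquad\text{in mean square as }R\to\infty.$$

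*ii) Each measure $f(\cdot,X,T)\,d\theta$ is admissible. If $v$ is the corresponding solution of (7), then, in the sense of distributions,*

$$\partial_Tf+\partial_X(vf)=0. \tag{21}$$

The proof identifies the limit with a fixed-point form of (21) known from generalized hydrodynamics [22].

#### 1. The ensemble

Put $u_0=\int_{-\infty}^Xf_0\,dX'$ and $H_0=X\sin\theta-Gu_0$. For each $\theta$, the map $X\mapsto H_0$ is an increasing bijection of $\mathbb R$. Define $n$ and $\mathcal N$ by

$$n(\theta,H_0(\theta,X))=\frac{f_0}{\sin\theta-Gf_0},\qquad \mathcal N(\theta,H)=\int_{-\infty}^Hn(\theta,H')\,dH'.$$

Then $n$ is continuous and compactly supported, and $u_0=\mathcal N(\theta,H_0)$. Let $\psi_R$ have Poisson data with intensity $n(\theta,y/R)$, whose total mass is $O(R)$.

#### 2. The law of large numbers

Fix $(X,T)$. Write $\mu=\mu_{RX,RT}$ and $\xi=X\sin\theta-T\sin2\theta$, and let $u_R$ be the density of $\mathbb E\mu/R$. The function $p'$ differs from the unit step by an integrable function. Lemma 1 i) and the Mecke formula therefore give

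$$u_R(\theta)=\mathbb E\,\mathcal N(\theta,h_\theta/R)+O(1/R). \tag{22}$$

In particular, $u_R$ is uniformly bounded. Lemma 1 ii) and the Poincaré inequality give, for bounded $g$,

$$\operatorname{Var}(\mu[g]/R)\le C\|g\|_\infty^2/R. \tag{23}$$

Split $G(\theta,\cdot)$ into $\min(G,\ln R)$ and a remainder. Apply (23) to the first part and the bound on $u_R$ to the second. This shows that $\mathbb E|G\mu(\theta)/R-Gu_R(\theta)|\to0$. By (10) and Lemma 1 iv),

$$\mathbb E\,\big|h_\theta/R-\xi+Gu_R(\theta)\big|\to0. \tag{24}$$

Let $u$ be a weak $L^2$ limit point of $u_R$. Along the subsequence $Gu_R\to Gu$ pointwise, so (22) and (24) give

$$u=\mathcal N(\theta,H),\qquad H=\xi-Gu. \tag{25}$$

For two solutions of (25), the monotonicity of $\mathcal N$ implies

$$0\le\int(u-u')(H-H')\,d\theta=-\mathcal E(u-u').$$

The solution is thus unique, and at $T=0$ it is $u_0$. Hence $u_R\to u$, and (23) gives $\mu[g]/R\to\int gu\,d\theta$ in mean square.

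#### 3. The limit equation

The map $H\mapsto H+G\mathcal N(\cdot,H)$ is continuously differentiable on $C[0,\pi]$. Its derivative $c\mapsto c+G(nc)$ is a compact perturbation of the identity. It is injective, because $c+G(nc)=0$ implies $\int nc^2d\theta+\mathcal E(nc)=0$. By the inverse function theorem and uniqueness, $H$ is $C^1$ in $(X,T)$.

With $n$ evaluated at $(\theta,H)$, set $f=u_X=nH_X$ and $j=-u_T=-nH_T$. Then $f$ is continuous, $f_T+j_X=0$, and part i) follows from $\partial_x\mu=\varrho$. Differentiating (25) gives

$$H_X=\sin\theta-Gf,\qquad -H_T=\sin2\theta-Gj.$$

Consequently $(\sin\theta-Gf)\,j=(\sin2\theta-Gj)\,f$.

By (13) and (24), $H$ is nondecreasing in $X$, so $f\,d\theta$ is admissible. The bound $|\jmath|\le6\varrho$ passes to the limit as $|j|\le6f$. Thus $j=vf$ with $v$ the bounded solution of (7). ∎

## IV. Dark solitons and other many-body systems

Equations of the form (21) have been proved for hard rods [23] and for the box-ball automaton [24], where the particles can be located exactly. Effective velocities have been proved for the Toda lattice at thermal equilibrium, using localization of the Lax eigenvectors [25]. The argument above needs neither soliton positions nor localization. It uses the exact response of the field to one added soliton, and the positivity of the energy $\mathcal E$.

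The comparison with hard rods also explains (6). Rods cannot fill more than the available length, and for solitons the free fraction of length is $\gamma(\theta)/\sin\theta$. Reference [1] observed that no entropy principle restricts the eigenvalue distribution. Theorem 1 shows that in the thermodynamic limit there is exactly one restriction, and that it is of this excluded-volume type.

References [1,2] associate the transition at $\beta=2$ with the dispersive shock produced by their pulses. By Theorem 2, the same free energy belongs to a state that is homogeneous in space and stationary in time. The free energy alone therefore cannot predict a macroscopic shock. For the ensembles of Theorem 3 the macroscopic evolution is given by (21), and the density remains continuous at all times.

## V. Conclusions

I have characterized the densities of states of ergodic dark-soliton gases by the single inequality (6). For these states I have derived the equation of state and all free energies with $\beta\ge1$. For slowly varying Poisson ensembles I have derived the kinetic equation from the wave equation.

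The invariant measures are obtained by compactness, and I do not claim that they are unique or mixing. Theorem 3 concerns the ensembles constructed in its proof, not all fields with the same initial DOS. The proofs use the self-adjointness of $L$ and do not cover the focusing equation.

## Appendix A: Uniform bounds on multisolitons

Compactness results of this kind are known for reflectionless operators [26]. I include a proof because Appendix B uses its ingredients.

With $\Delta=\operatorname{diag}(e^{\xi_{\theta_k}-y_k})$, we have $Y=Y_0\Delta$ and $M=\Delta M_0\Delta$, where $Y_0$ and $M_0>0$ are constant. Thus $\Phi\Delta=Y_0(\Delta^{-2}+M_0)^{-1}$ is bounded and vanishes as $x\to-\infty$. Also

$$(w_\theta)_k=\frac{\Delta_{kk}\,e^{\xi_\theta}}{2\sin\frac{\theta+\theta_k}2}.$$

It follows that $e^{i\theta/2-\xi_\theta}F_\theta$ is a rational function of $\zeta=e^{i\theta}$, with poles only on $|\zeta|=1$. For $|\zeta|<1$ it is bounded in $x$ and has a nonzero limit at $-\infty$. At $\zeta=0$ it equals $(0,i/\sqrt2)^T$.

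Let $\mathrm{Im}\,\theta>0$. If $0<\mathrm{Re}\,\theta<\pi$, then $F_\theta$ decays at $-\infty$ and $\mathrm{Im}\,\lambda<0$. If $-\pi<\mathrm{Re}\,\theta<0$, then it decays at $+\infty$ and $\mathrm{Im}\,\lambda>0$. In both cases (3) gives $|F_1|<|F_2|$. So $B=F_1/F_2$ maps the unit disc into itself and vanishes at 0. Therefore

$$|B|\le|\zeta|,\qquad B=\sum_{k\ge1}B_k\zeta^k,\qquad |B_k|\le1. \tag{A1}$$

Comparing coefficients in the Riccati equation $B_x=-i(\zeta+\zeta^{-1})B+\psi-\bar\psi B^2$ gives, with $B_0=0$,

$$\psi=iB_1,\qquad \partial_xB_k=-i(B_{k+1}+B_{k-1})-\bar\psi\sum_{l=1}^{k-1}B_lB_{k-l}. \tag{A2}$$

Hence $|\psi|\le1$, and every $x$-derivative of $\psi$ is a fixed polynomial in the $B_k$ and $\bar B_k$. Equation (1) then bounds the $t$-derivatives.

Conversely, (A2) expresses each $B_k$ through $\psi$, $\bar\psi$ and their $x$-derivatives, so $B$ extends continuously to $\Omega$. Its Riccati equation in $t$ is a polynomial differential equation in the Banach algebra with norm $\sum_k2^{-k}|B_k|$, on which the coefficient shifts are bounded. By uniqueness for this equation, the profile at $t=0$ determines the element of $\Omega$.

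Finally, let $\varphi$ be a combination of the $\varphi_k$ with $\|\varphi\|_2=1$. Then $\|\varphi_x\|_2\le\|L\varphi\|_2+\|Q\varphi\|_2\le2$, and so $|\varphi(x)|^2\le\|\varphi\|_2\|\varphi_x\|_2\le2$. The $2\times2$ matrix $\Phi\Phi^*$ thus has norm at most 2 and trace at most 4. This proves (5).

## Appendix B: Calculation of the growth of the transfer matrix

By continuity it suffices to prove (14) for multisolitons. The symmetry $F\mapsto\sigma_1\bar F$, $\lambda\mapsto\bar\lambda$ allows us to take $\mathrm{Im}\,\theta>0$. All constants below depend only on $\theta$.

I first bound $r_\theta$. For a real function $g$, let $\mathcal V(g)$ be the variance of $\sum_{k\in S}g(\theta_k)$. By (12),

$$\mathcal V(g)=\frac12\sum_{k,l}K_{kl}^2\,[g(\theta_k)-g(\theta_l)]^2+\sum_k(K-K^2)_{kk}\,g(\theta_k)^2, \tag{B1}$$

and all the weights are nonnegative. Since $\det M_S$ depends on $(x,t)$ only through $\exp(2\sum_{k\in S}\xi_{\theta_k})$,

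$$2\mathcal V(\sin\theta')=\varrho[\sin\theta']\le4,\qquad 2\mathcal V(\sin2\theta')=\jmath[\sin2\theta']\le24.$$

The curve $c(\theta')=(\sin\theta',\sin2\theta')$, $0\le\theta'\le\pi$, is a simple regular loop. Its two ends meet transversally at the origin, so it is a bi-Lipschitz image of $\mathbb R/\pi\mathbb Z$. The function $g=G(\theta,\cdot)$ is smooth and vanishes at $0$ and $\pi$. Therefore

$$|g(\theta')-g(\theta'')|\le C|c(\theta')-c(\theta'')|,\qquad |g(\theta')|\le C|c(\theta')|.$$

Equation (B1) now gives $\mathcal V(g)\le C$ for every multisoliton.

Tilting the law of $S$ by $e^{-2u\Xi}$ amounts to replacing $y_k$ by $y_k+ug(\theta_k)$, which gives another multisoliton. Call its variance $\mathcal V_u$. Taylor's formula yields

$$0\le r_\theta=2\int_0^1(1-u)\,\mathcal V_u(g)\,du\le C. \tag{B2}$$

Next, $F=F_\theta$ and $\tilde F=\sigma_1\overline{F_{-\bar\theta}}$ solve (2) for the same $\lambda$. By (A1), $|F_1|\le|\zeta||F_2|$ and $|\tilde F_2|\le|\zeta||\tilde F_1|$. The two vectors are therefore uniformly transversal, and $|F||\tilde F|$ is comparable to their constant Wronskian. Hence

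$$\ln\|\mathsf T_\ell\|=\left|\ln\frac{|F(\ell,s\ell)|}{|F(0,0)|}\right|+O(1).$$

By (A1) and (3), $|F|^2$ is comparable to $|F^*\sigma_3F|=2|\mathrm{Im}\,\lambda|\,e^{2h_\theta}$. Since $h_\theta$ increases along the line by (13),

$$\ln\|\mathsf T_\ell\|=h_\theta(\ell,s\ell)-h_\theta(0,0)+O(1).$$

Substituting (10) and using (B2) gives (14).
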